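# A Short Analysis of the Path Tester: $\widetilde O(\sqrt d)$ Monotonicity Testing on Hypergrids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Black, Chakrabarty, and Seshadhri (FOCS 2023) showed that monotonicity of $f:[n]^d\to\{0,1\}$ can be tested non-adaptively, with one-sided error, using $\varepsilon^{-2}d^{1/2+o(1)}$ queries for every $n$. Their proof combines a directed Talagrand inequality with a long combinatorial analysis of shifted random walks.

We give a short, self-contained proof that needs neither ingredient. It also improves the bound to $\widetilde O(\varepsilon^{-2}\sqrt d)$, answering a question from their paper. The idea is to average $f$ along an upward random walk and apply an elementary $L^2$ inequality to the average. The same bound holds for product measures on $\mathbb R^d$.

## 1 Introduction

Monotonicity testing is one of the oldest problems in property testing [GGLRS00, DGLRRS99]. We study it for functions $f:[n]^d\to\{0,1\}$, where the hypergrid $[n]^d$ carries the coordinatewise order $\preceq$.

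A pair $x\preceq y$ with $f(x)>f(y)$ is a *violation*, and $f$ is *monotone* if it has none. Let $\varepsilon_f$ be the least fraction of values that must be changed to make $f$ monotone, and call $f$ *$\varepsilon$-far* if $\varepsilon_f\ge\varepsilon$. A *non-adaptive, one-sided tester* fixes its queries in advance, always accepts monotone functions, and rejects $\varepsilon$-far functions with probability at least $2/3$.

For the hypercube ($n=2$), Khot, Minzer, and Safra [KMS18] gave a tester with $\widetilde O(\varepsilon^{-2}\sqrt d)$ queries, and the dependence on $d$ is nearly optimal [CWX17]. For general $n$, Black, Chakrabarty, and Seshadhri [BCS23b] achieved $\varepsilon^{-2}d^{1/2+O(1/\log\log d)}$ queries. They asked whether the excess over $\varepsilon^{-2}\sqrt d$ can be made polylogarithmic in $d$. We reprove their theorem in this stronger form.

> **Theorem 1.1.** For all $n,d\ge1$ and $\varepsilon\in(0,1)$, monotonicity of $f:[n]^d\to\{0,1\}$ has a non-adaptive, one-sided tester making $O(\varepsilon^{-2}\sqrt d\,\log^{9/2}(2d))$ queries.

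Given a product probability measure $\mu$ on $\mathbb R^d$, define $\varepsilon_f$ as the infimum of $\mu(f\ne h)$ over measurable monotone Boolean functions $h$.

> **Theorem 1.2.** The same query bound holds for measurable $f:\mathbb R^d\to\{0,1\}$ under any product probability measure.

The proof in [BCS23b] has two parts, and we replace both.

- *Isoperimetry.* They use the robust directed Talagrand inequality for hypergrids, which is the main theorem of [BCS23a]. We use a directed Poincaré inequality in $L^2$, proved here in about a page.
- *Random walks.* They extract a regular subgraph of violated edges, repeatedly translate it using flows, and color its edges red and blue. We use one lemma about random chains of sets, proved with a Chernoff bound.

The only outside results used are textbook facts.

### 1.1 Algorithm Description

Logarithms are base $2$. Until §7, $n\ge2$ is a power of two. We use the walk of [BCS23b].

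**Definition 1.3 (Upward walk).** Given $x\in[n]^d$, draw a *proposal* $c_i\in[n]$ independently for each $i\in[d]$, as follows.

1. Pick $q$ uniformly from $\{1,\dots,\log n\}$.
2. Pick a uniformly random cyclic interval of $2^q$ elements of $[n]$ containing $x_i$.
3. Let $c_i$ be a uniformly random element of this interval other than $x_i$.

For $S\subseteq[d]$, let $x^S$ have $i$th coordinate $\max(x_i,c_i)$ if $i\in S$, and $x_i$ otherwise. A *walk of length $s$* from $x$ ends at $x^S$, where $S$ is a uniformly random $s$-subset of $[d]$.

> **Algorithm 1 (Path test).**
> 1. Pick $s$ uniformly from $\{1,2,4,\dots,2^{\lfloor\log d\rfloor}\}$.
> 2. Pick $x\in[n]^d$ uniformly and take a walk of length $s$ from $x$, ending at $y$.
> 3. Reject if $f(x)>f(y)$.

> **Theorem 1.4 (Main Theorem).** If $f:[n]^d\to\{0,1\}$ is $\varepsilon$-far from monotone, then Algorithm 1 rejects with probability $\Omega\big(\varepsilon^2d^{-1/2}\log^{-9/2}(nd)\big)$.

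Algorithm 1 is one of the tests run in Step 2 of the algorithm of [BCS23b]. So Theorem 1.4 implies their Main Theorem, and shows that their downward and shifted tests can be dropped. Theorems 1.1 and 1.2 are derived from it in §7.

### 1.2 Analysis Overview

This subsection is informal and ignores logarithmic factors. Let $R$ be the rejection probability.

**Smoothing.** Let $F(x)$ be the expected value of $f$ at the end of a walk from $x$, whose length is uniform between $\tau$ and $2\tau$. Such a walk moves the uniform distribution by $O(\tau/\sqrt d)$ in total variation. It therefore changes $f$ from $0$ to $1$ about as often as from $1$ to $0$, and changes of the second kind are violations. So if $R$ is small and $\tau$ is a small multiple of $\varepsilon\sqrt d$, then $F$ is close to $f$. In particular, $F$ is far from monotone.

**Energy.** The directed Poincaré inequality now gives $\mathcal E(F)\gtrsim\varepsilon$. Here $\mathcal E(F)$ is the expected sum, over coordinates, of the *squared* decrease in $F$ caused by one step in that coordinate.

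**Why the tester sees squares.** Suppose $f$ switches once from $0$ to $1$ along the walk, and a step in coordinate $i$ lowers $F$ by $\eta$. That step must then delay the switch by about $\eta\tau$ steps. A test of length about $\eta\tau$ starts in this stretch with probability about $\eta$, and uses coordinate $i$ with probability about $\eta\tau/d$. This suggests
$$R\gtrsim(\tau/d)\,\mathcal E(F)\gtrsim\varepsilon^2/\sqrt d .$$
The Drop Lemma (Lemma 3.5) makes this precise for arbitrary $f$.

**Why $n$ causes no trouble.** Once $x$ and the proposals are fixed, $S\mapsto f(x^S)$ is a function on a hypercube, and the Drop Lemma is applied to that function. Averaging over the proposals weights a jump of length $\ell$ by at least about $1/\ell$. These are the weights that the Poincaré inequality needs.

**Road map.** §2 collects facts about the walk. §3 states the two key lemmas, and §4 deduces Theorem 1.4 from them. They are proved in §5 and §6. In §7 we remove the dependence on $n$.

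### 1.3 Related Work

Testers on hypergrids with $\widetilde O(d/\varepsilon)$ queries appear in [DGLRRS99, BRY14]. Path testers and their link to directed isoperimetry originate with Chakrabarty and Seshadhri [CS16]. On hypergrids, the dependence on $d$ was lowered to $\widetilde O(d^{5/6})$ in [BCS18, BCS20], and to $\mathrm{poly}(n)\cdot\widetilde O(\sqrt d)$ in [BKKM23, BCS23a]. Even adaptive testers need $d^{1/2-o(1)}$ queries [CCCPS25].

Closest to our method is the work of Ferreira Pinto [Fer24]. He proved a directed $L^2$ Poincaré inequality on $[0,1]^d$ and used it to test Lipschitz functions with directional derivative queries. Fei and Ferreira Pinto [FF25] proved the hypercube version, which is the case $n=2$ of Lemma 3.2 up to the constant.

Our proof of Lemma 3.2 follows their strategy of descending along the gradient of the energy and showing that different coordinates do not work against each other. We replace their heat flow by a minimization in the style of Ekeland [Eke74]. On a line we use the classical max–min formula for isotonic regression [ABERS55].

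Claim 4.1 is an averaged form of the persistence argument of [KMS18]. The use of a tail bound in §5 is modeled on the standard proof of the Level-1 inequality [OD14]. The diagonal test in §7 is adapted from Harms and Yoshida [HY22]. To our knowledge, the Drop Lemma and the reduction of Boolean testing to an $L^2$ inequality by smoothing are new.

### 1.4 Discussion

For $n=2$, our argument reproves the testing theorem of [KMS18], up to logarithmic factors, without their isoperimetric theorem. We do not prove the weighted Talagrand inequality conjectured in [BCS23a], which had been the proposed route to Theorem 1.1. We have not tried to optimize the logarithms.

## 2 Technical Preliminaries

Write $a_+=\max(a,0)$. For real functions on $[n]^d$, let $\langle F,G\rangle=\mathbb E_x[F(x)G(x)]$ with $x$ uniform, and let $\|\cdot\|$ be the associated norm.

### 2.1 Standard Inequalities

- **Hoeffding's lemma** [Hoe63]. If $Y$ is the average of $k$ independent $[0,2]$-valued variables of mean $1$, then $\mathbb E\,e^{\lambda(Y-1)}\le e^{\lambda^2/(2k)}$ for all real $\lambda$.
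- **Chernoff bound without replacement** [Hoe63]. Let $I\subseteq[d]$, let $B$ be a uniform $s$-subset of $[d]$, and let $X=|B\cap I|$ have mean $m$. For $\Delta>0$, we have $\Pr[|X-m|>\Delta]\le2e^{-\Delta^2/(2m+\Delta)}$.
- **Maclaurin's inequality.** Given a list of nonnegative reals, the product of a uniformly random $u$ of them (without replacement) has expectation at most the $u$th power of their mean.

### 2.2 The Walk Distribution and Random Chains

Let $K(a,b)=\Pr[c_i=b\mid x_i=a]$.

**Fact 2.1.** For $a\ne b$, we have $K(a,b)=K(b,a)\ge 1/(8|a-b|\log n)$.

*Proof.* Given $q$, the probability of proposing $b$ from $a$ is a fixed multiple of the number of intervals containing both. This gives symmetry. Now let $2^q$ be the least power of two that is at least $\min(2|a-b|,n)$. This $q$ is chosen with probability $1/\log n$. At least half the intervals of this size through $a$ contain $b$, and $2^q<4|a-b|$. ∎

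Let $R_s$ be the rejection probability of Algorithm 1 when it uses length $s$. Put
$$R=R_1+R_2+R_4+\dots+R_{2^{\lfloor\log d\rfloor}}.$$
Whenever $\tau$ appears, it is a power of two satisfying
$$48\,\tau^2\log(2d)\le d.\tag{1}$$
We work with three independent random objects:

- a uniform point $x\in[n]^d$, together with its proposals $c$;
- a uniformly random maximal chain $\emptyset=S_0\subset S_1\subset\dots\subset S_d=[d]$;
- a uniform time $t\in\{\tau,\dots,2\tau-1\}$.

The next lemma says that a segment in the middle of a walk behaves like a fresh test.

**Lemma 2.2 (Restart Lemma).** For $0\le u\le2\tau$ and $1\le s\le\tau$:

(a) $\Pr[f(x^{S_u})>f(x^{S_{u+s}})]\le e\,(R_s+d^{-3})$;

(b) $|\mathbb E f(x^{S_u})-\mathbb E f(x)|\le6\tau/\sqrt d$.

*Proof.* Let $\nu(a)=n\Pr[\max(x_1,c_1)=a]$. Since $K$ is symmetric, $c_1$ is uniform. So $0\le\nu\le2$, and $\nu$ has average $1$.

Condition on $T=S_u$ and $B=S_{u+s}\setminus S_u$. The pairs $(x^T,x^{T\cup B})$ and $(x,x^B)$ each have independent coordinates, whose laws differ only for $i\in T$. In such a coordinate the two points of a pair agree. The common value has density $\nu$ for the first pair and is uniform for the second. Averaging over $T$, a uniform $u$-subset of $[d]\setminus B$, gives for every function $\phi$
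$$\mathbb E\,\phi(x^{S_u},x^{S_{u+s}})=\mathbb E\big[Z\,\phi(x,x^B)\big],\qquad Z=Z(x,B)=\mathbb E_T\prod_{i\in T}\nu(x_i).$$
Let $Y$ be the average of $\nu(x_i)$ over the $d-s\ge d/2$ coordinates outside $B$. Maclaurin's inequality gives $Z\le Y^u\le e^{u(Y-1)}$. By Hoeffding's lemma, $\mathbb EZ^r\le e^{4r^2\tau^2/d}$ for all $r\ge1$.

For (a), take $r=d/(8\tau^2)$ and use $Z\le e+e^{1-r}Z^r$. The probability in question is at most $eR_s+e^{1-r/2}$, and $e^{-r/2}\le d^{-3}$ by (1).

For (b), note that $\mathbb EZ=1$. The difference is therefore at most
$$\mathbb E|Z-1|\le(\mathbb EZ^2-1)^{1/2}\le(e^{16\tau^2/d}-1)^{1/2}\le6\tau/\sqrt d.\qquad∎$$

## 3 Energy and Drops

We now state the two key lemmas. The first concerns real functions on the hypergrid.

**Definition 3.1 (Energy).** For $F:[n]^d\to\mathbb R$, let
$$\mathcal E_i(F)=\mathbb E\big[(F(x)-F(x^{\{i\}}))_+^2\big],\qquad\mathcal E(F)=\sum_{i=1}^d\mathcal E_i(F).$$

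**Lemma 3.2 (Directed Poincaré Inequality).** For every $F:[n]^d\to\mathbb R$ there is a monotone $G:[n]^d\to\mathbb R$ with $\|F-G\|^2\le64\log n\cdot\mathcal E(F)$.

**Corollary 3.3.** For every Boolean $f$ and every real $F$ on $[n]^d$,
$$\varepsilon_f\le8\|f-F\|^2+512\log n\cdot\mathcal E(F).$$
In particular, $R_1\ge\varepsilon_f/(512\,d\log n)$.

*Proof.* Take $G$ from Lemma 3.2. The Boolean function $\mathbf 1[G\ge1/2]$ is monotone, and it differs from $f$ only where $|f-G|\ge1/2$. Hence $\varepsilon_f\le4\|f-G\|^2\le8\|f-F\|^2+8\|F-G\|^2$. For the second statement, take $F=f$ and note that $\mathcal E(f)=dR_1$. ∎

The second lemma concerns Boolean functions of sets, and does not involve $n$.

**Definition 3.4 (Drops).** For $g:2^{[d]}\to\{0,1\}$, the *drop* of coordinate $i$ is
$$\gamma_i(g)=\mathbb E\big[g(S_t)-g(S_t\cup\{i\})\big].$$
The *violation rates* of $g$ are
$$\rho_s(g)=\Pr[g(S_{t+1-s})>g(S_{t+1})],\qquad\rho(g)=d^{-3}+\max_{s\in\{1,2,4,\dots,\tau\}}\rho_s(g).$$

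**Lemma 3.5 (Drop Lemma).** For every $g:2^{[d]}\to\{0,1\}$,
$$\sum_{i=1}^d(\gamma_i(g))_+^2=O\Big(\frac{d\log^2d}{\tau}\,\rho(g)\Big).$$

## 4 Tester Analysis

### 4.1 The Smoothed Function

Define
$$F(x)=\mathbb E\big[f(x^{S_t})\mid x\big].$$
We bound both terms in Corollary 3.3 for this $F$.

**Claim 4.1.** $\|f-F\|^2=O(\tau R+\tau/\sqrt d)$.

*Proof.* By Jensen's inequality, and because $f$ is Boolean,
$$\|f-F\|^2\le\Pr[f(x)\ne f(x^{S_t})]=2\Pr[f(x)>f(x^{S_t})]+\mathbb Ef(x^{S_t})-\mathbb Ef(x).$$
If $f(x)>f(x^{S_t})$, then one of the first $2\tau$ steps of the walk is a violation. By Lemma 2.2, the right side is at most $4e\tau(R_1+d^{-3})+6\tau/\sqrt d$. ∎

**Claim 4.2.** $\displaystyle\mathcal E(F)=O\Big(\frac{d\log^2d}{\tau}R+\frac{\tau^2}{d}\Big)$.

*Proof.* Let $g(S)=f(x^S)$. This is a random function, determined by $x$ and $c$.

Fix $i$, and condition on $x$ and $c_i$. The points $x$ and $x^{\{i\}}$ agree outside coordinate $i$. So we can couple the walks defining $F(x)$ and $F(x^{\{i\}})$ to share $S_t$ and the proposals $c_j$ for $j\ne i$, with fresh proposals in coordinate $i$.

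If $i\notin S_t$, these walks end at $x^{S_t}$ and $x^{S_t\cup\{i\}}$. The event $i\in S_t$ has probability at most $2\tau/d$, and on it $g(S_t)-g(S_t\cup\{i\})=0$. Hence
$$F(x)-F(x^{\{i\}})\le\mathbb E[\gamma_i(g)\mid x,c_i]+2\tau/d.$$
Take positive parts, square, apply Jensen's inequality, and sum over $i$. With the Drop Lemma, this gives
$$\mathcal E(F)\le2\,\mathbb E\sum_i(\gamma_i(g))_+^2+\frac{8\tau^2}d=O\Big(\frac{d\log^2d}\tau\,\mathbb E\rho(g)+\frac{\tau^2}d\Big).$$
Lemma 2.2(a) gives $\mathbb E\rho_s(g)\le e(R_s+d^{-3})$. Bounding the maximum in $\rho(g)$ by a sum, we get $\mathbb E\rho(g)=O(R+d^{-3}\log d)$. The second term contributes $O(d^{-2}\log^3d)=O(\tau^2/d)$ to the bound on $\mathcal E(F)$. ∎

### 4.2 Combining the Bounds: Proof of Theorem 1.4

Let $L=\log(nd)$, so that $L\ge\log(2d)$. Algorithm 1 rejects with probability at least $R/L$. It therefore suffices to show that $R=\Omega(\varepsilon^2d^{-1/2}L^{-7/2})$.

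Substitute the two claims into Corollary 3.3, and use $\tau\le d/\tau$. We get an absolute constant $C$ such that, for every power of two $\tau$ satisfying (1),
$$\varepsilon\le C\Big(\frac\tau{\sqrt d}+\frac{L\tau^2}d+\frac{dL^3}\tau R\Big).\tag{2}$$
Put $\alpha=\min\{1/7,\,1/(4C)\}$ and $\tau_0=\alpha\varepsilon\sqrt{d/L}$.

If $\tau_0\ge1$, let $\tau$ be the power of two in $(\tau_0/2,\tau_0]$. Then (1) holds, and the first two terms of (2) contribute at most $2C\alpha\varepsilon\le\varepsilon/2$. Thus $R=\Omega(\varepsilon\tau_0/(dL^3))$.

If $\tau_0<1$, the same bound follows from $R\ge R_1\ge\varepsilon/(512\,dL)$.

Substituting the value of $\tau_0$ completes the proof. ∎

## 5 Proof of the Drop Lemma, Lemma 3.5

We omit $g$ from the notation. Given $S_t$, the next element of the chain is uniform outside $S_t$. Therefore
$$\sum_i(\gamma_i)_+\le\sum_i\Pr[g(S_t)>g(S_t\cup\{i\})]\le d\rho_1\le d\rho.$$
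So the coordinates with $\gamma_i<4/\tau$ contribute at most $4d\rho/\tau$ to $\sum_i(\gamma_i)_+^2$. The remaining coordinates are handled by the following claim, in which $\Lambda=12\ln d$.

**Claim 5.1.** Let $4/\tau\le\eta\le1$, and let $I$ be a set of $k\ge1$ coordinates with $\gamma_i\ge\eta$ for all $i\in I$. Then $k\eta^2\le512\,\Lambda\rho\,d/\tau$.

By the claim, if the $k$th largest drop is at least $4/\tau$, then its square is at most $512\Lambda\rho d/(\tau k)$. Summing over $k\le d$ proves the lemma.

*Proof of Claim 5.1.* Let $\sigma$ be the largest number of the form $2^j$, $j\in\mathbb Z$, that is at most $\max(\eta/4,\rho)$. This maximum lies in $[1/\tau,2)$, so $s=\sigma\tau$ is one of $1,2,4,\dots,\tau$. Consider the $s$ steps of the chain that end at time $t+1$, and define
$$B=S_{t+1}\setminus S_{t+1-s},\qquad W=g(S_{t+1-s})-g(S_{t+1}),\qquad X=|B\cap I|.$$
The set $B$ is a uniform $s$-subset of $[d]$, independent of $t$. So $X$ has mean $m=ks/d$.

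Shifting $t$ by $r\le\tau$ changes its law by $r/\tau$ in total variation. Hence
$$|\mathbb EW|\le\sigma,\qquad|\mathbb Eg(S_{t+1})-\mathbb Eg(S_t)|\le1/\tau.\tag{3}$$
We now bound $\mathbb E[W(X-m)]$ from both sides.

*Lower bound.* Fix $i\in I$, and condition on $t$ and on $i\in B$. Then $S_{t+1-s}$ and $S_{t+1}\setminus\{i\}$ are uniform subsets of $[d]\setminus\{i\}$, of sizes $t+1-s$ and $t$ respectively. Each is within total variation distance $2\tau/d$ of a uniform subset of $[d]$ of the same size. Thus
$$\begin{aligned}\mathbb E[W\mid i\in B]&\ge\mathbb Eg(S_{t+1-s})-\mathbb Eg(S_t\cup\{i\})-4\tau/d\\&=\mathbb EW+\big(\mathbb Eg(S_{t+1})-\mathbb Eg(S_t)\big)+\gamma_i-4\tau/d\\&\ge\mathbb EW+\eta/2.\end{aligned}$$
The last step uses (3) and $4\tau/d\le1/\tau\le\eta/4$. Multiplying by $\Pr[i\in B]=s/d$ and summing over $i\in I$ gives
$$\mathbb E[W(X-m)]\ge m\eta/2.\tag{4}$$

*Upper bound.* Let $\Delta=\sqrt{\Lambda\max(m,\Lambda)}$. By the Chernoff bound, $\Pr[|X-m|>\Delta]\le2e^{-\Lambda/3}=2d^{-4}$. Also, $-m\le X-m\le d$ always holds. Therefore
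$$\mathbb E[W(X-m)]\le\Delta\Pr[W=1]+\min(m,\Delta)\Pr[W=-1]+2d^{-3}.$$
Here $\Pr[W=1]=\rho_s\le\rho$. By (3),
$$\Pr[W=-1]=\rho_s-\mathbb EW\le\rho+\sigma\le2\rho+\eta/4.$$
Since $2d^{-3}\le\Delta\rho$, we obtain
$$\mathbb E[W(X-m)]\le4\Delta\rho+m\eta/4.\tag{5}$$

Together, (4) and (5) give $m\eta\le16\Delta\rho$. The quantity to be bounded is $k\eta^2\tau/d=m\eta^2/\sigma$.

- If $m\le\Lambda$, then $\Delta=\Lambda$. Since $\sigma>\eta/8$, we get $m\eta^2/\sigma\le8m\eta\le128\Lambda\rho$.
- If $m>\Lambda$, then $\Delta=\sqrt{m\Lambda}$, so $m\eta^2\le256\Lambda\rho^2$. Since $\sigma>\rho/2$, we get $m\eta^2/\sigma\le512\Lambda\rho$. ∎

## 6 Proof of the Directed Poincaré Inequality, Lemma 3.2

We begin with a single line.

**Claim 6.1.** For every $F:[n]\to\mathbb R$ there is a nondecreasing $G$ with
$$\sum_a(F(a)-G(a))^2\le2\sum_{a<b}\frac{(F(a)-F(b))_+^2}{b-a}.$$

*Proof.* Let $\bar F[u,v]$ be the average of $F$ on $\{u,\dots,v\}$, and set $G(a)=\max_{u\le a}\min_{v\ge a}\bar F[u,v]$. Increasing $a$ enlarges the range of the maximum and shrinks that of the minimum, so $G$ is nondecreasing.

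Taking $u=a$ shows that $G(a)\ge\bar F[a,v]$ for some $v\ge a$. By Jensen's inequality,
$$(F(a)-G(a))_+^2\le\sum_{b=a}^v\frac{(F(a)-F(b))_+^2}{v-a+1}\le\sum_{b>a}\frac{(F(a)-F(b))_+^2}{b-a}.$$
Taking $v=a$ shows that $G(a)\le\bar F[u,a]$ for some $u\le a$. In the same way,
$$(G(a)-F(a))_+^2\le\sum_{b<a}\frac{(F(b)-F(a))_+^2}{a-b}.$$
Add the two bounds and sum over $a$. ∎

Call $(x,y)$ an *$i$-edge* if $x_i<y_i$ and the two points agree in all other coordinates. Then
$$\mathcal E_i(F)=n^{-d}\sum_{i\text{-edges }(x,y)}K(x_i,y_i)\,(F(x)-F(y))_+^2.$$
This is a continuously differentiable function of $F$. Its gradient with respect to $\langle\cdot,\cdot\rangle$ is $2D_i$, where
$$D_i=\sum_{i\text{-edges }(x,y)}K(x_i,y_i)\,(F(x)-F(y))_+\,(\mathbf 1_x-\mathbf 1_y)$$
and $\mathbf 1_x$ is the indicator of the point $x$. Put $A=16\log n$.

**Claim 6.2.** For every $F$, we have $\|\sum_iD_i\|^2\ge\mathcal E(F)/A$.

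*Proof.* We show that $\|D_i\|^2\ge\mathcal E_i(F)/A$, and that $\langle D_i,D_j\rangle\ge0$ for $i\ne j$.

Apply Claim 6.1 to every line in direction $i$. By Fact 2.1, this gives a function $G$ that is nondecreasing in coordinate $i$ and satisfies $\|F-G\|^2\le A\,\mathcal E_i(F)$. The formula for $D_i$ shows that $\langle D_i,F\rangle=\mathcal E_i(F)$ and $\langle D_i,G\rangle\le0$. So
$$\mathcal E_i(F)\le\langle D_i,F-G\rangle\le\|D_i\|\sqrt{A\,\mathcal E_i(F)},$$
which is the first assertion.

Next, expand $\langle D_i,D_j\rangle$ as a sum over pairs consisting of an $i$-edge and a $j$-edge with a common endpoint. Each pair spans a unique axis-parallel rectangle, and opposite sides of a rectangle have the same weight $K$.

Let $F_{00},F_{10},F_{01},F_{11}$ be the values at the corners of one rectangle, with the first index referring to coordinate $i$. Its four pairs contribute a positive multiple of
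$$\big[(F_{00}-F_{10})_+-(F_{01}-F_{11})_+\big]\cdot\big[(F_{00}-F_{01})_+-(F_{10}-F_{11})_+\big].$$
Without the positive parts, both brackets equal $F_{00}-F_{10}-F_{01}+F_{11}$. Since $a\mapsto a_+$ is nondecreasing, the brackets cannot have opposite signs. So every rectangle contributes a nonnegative amount. ∎

*Proof of Lemma 3.2.* By Claim 6.2, wherever $\mathcal E>0$, the gradient of $\sqrt{\mathcal E}$ has norm at least $1/\sqrt A$. Let $G$ minimize
$$\Psi(G)=\sqrt{\mathcal E(G)}+\frac{\|G-F\|}{2\sqrt A}.$$
A minimizer exists because $\Psi$ is continuous and tends to infinity with $\|G\|$.

Suppose $\mathcal E(G)>0$. Moving $G$ against the gradient of $\sqrt{\mathcal E}$ at unit speed lowers the first term at rate at least $1/\sqrt A$. It raises the second at rate at most $1/(2\sqrt A)$. This contradicts minimality.

Hence $\mathcal E(G)=0$, which means that $G$ is monotone. Finally, $\Psi(G)\le\Psi(F)$ gives $\|F-G\|^2\le4A\,\mathcal E(F)$. ∎

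## 7 Proof of Theorem 1.1 and Theorem 1.2

Let $\mu=\prod_i\mu_i$ be either the uniform measure on $[n]^d$, now for arbitrary $n$, or the measure in Theorem 1.2. For $v\in(0,1)^d$, define $Q(v)$ by
$$Q(v)_i=\min\{a:\mu_i((-\infty,a])\ge v_i\}.$$
The map $Q$ preserves order and sends the uniform measure to $\mu$.

Let $N$ be the least power of two with $N\ge16d/\varepsilon$. For an offset $u\in(0,1)^d$, define $f_u:[N]^d\to\{0,1\}$ by
$$f_u(z)=f\big(Q((z-u)/N)\big).$$

> **Algorithm 2 (One round).** Pick $u,u'\in(0,1)^d$ and $z\in[N]^d$ uniformly and independently.
> 1. Run Algorithm 1 on $f_u$.
> 2. (Diagonal test.) If $z+\mathbf 1\in[N]^d$ and $f_u(z)>f_{u'}(z+\mathbf 1)$, reject.

A round makes at most four non-adaptive queries, and rejects only when it finds a violation of $f$. Let $\beta$ be the rejection probability of the diagonal test.

**Claim 7.1.** $\mathbb E_u[\varepsilon_{f_u}]\ge\varepsilon_f-4(\beta+d/N)$.

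*Proof.* Let $z^+$ be $z+\mathbf 1$ with each coordinate reduced cyclically into $[N]$. It differs from $z+\mathbf 1$ with probability at most $d/N$. The bits $f_u(z)$ and $f_{u'}(z^+)$ have the same mean, so
$$\Pr[f_u(z)\ne f_{u'}(z^+)]=2\Pr[f_u(z)>f_{u'}(z^+)]\le2(\beta+d/N).$$
Compare both $f_u(z)$ and $f_{u'}(z)$ with $f_{u''}(z^+)$, for a third independent offset $u''$. This gives
$$\Pr[f_u(z)\ne f_{u'}(z)]\le4(\beta+d/N).\tag{6}$$

Next, we show that every monotone $h:[N]^d\to\{0,1\}$ satisfies
$$\Pr[f_{u'}(z)\ne h(z)]\ge\varepsilon_f.\tag{7}$$
The point $v=(z-u')/N$ is uniform in $(0,1)^d$, and the left side equals $\Pr[f(Q(v))\ne h(\lceil Nv\rceil)]$.

We can generate the pair $(Q(v),v)$ in the opposite order, by the usual randomized inverse of the quantile map. Draw $y\sim\mu$ and an independent uniform $r\in(0,1)^d$, and set
$$v_i=\mu_i((-\infty,y_i))+r_i\,\mu_i(\{y_i\}).$$
Then $v$ is uniform and $Q(v)=y$ almost surely. For fixed $r$, each $v_i$ is nondecreasing in $y_i$. So $h(\lceil Nv\rceil)$ is a measurable monotone function of $y$, where a coordinate $0$ is read as $1$. It therefore differs from $f(y)$ with probability at least $\varepsilon_f$, proving (7).

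For each $u$, apply (7) to a monotone function closest to $f_u$. The triangle inequality gives $\varepsilon_f\le\varepsilon_{f_u}+\Pr_{z,u'}[f_u(z)\ne f_{u'}(z)]$. Average over $u$ and use (6). ∎

Now let $f$ be $\varepsilon$-far. We claim that a round rejects with probability
$$\Omega\big(\varepsilon^2d^{-1/2}\log^{-9/2}(2d)\big).\tag{8}$$
This is clear if $\beta\ge\varepsilon/16$. Otherwise, Claim 7.1 gives $\mathbb E_u[\varepsilon_{f_u}]\ge\varepsilon/2$, and there are two cases.

- If $\varepsilon\ge1/d$, then $\log(Nd)=O(\log(2d))$. Theorem 1.4 and the bound $\mathbb E_u[\varepsilon_{f_u}^2]\ge\varepsilon^2/4$ give (8).
- If $\varepsilon<1/d$, then $\varepsilon d\log N=O(\log(2d))$. By Corollary 3.3, the walks of length one already reject with probability
$$\Omega\Big(\frac{\varepsilon}{d\log N\,\log(2d)}\Big)=\Omega\Big(\frac{\varepsilon^2}{\log^2(2d)}\Big),$$
which again gives (8).

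Running $O(\varepsilon^{-2}\sqrt d\log^{9/2}(2d))$ independent rounds proves both theorems. ∎

**Remark 7.2.** If the marginals $\mu_i$ are available only through samples, Claim 7.1 can be replaced by the domain reduction theorem [BCS20, Theorem 1.4], as in [BCS23b]. It states that, for $N$ at least a suitable polynomial in $d/\varepsilon$, the restriction of an $\varepsilon$-far function to the product of $N$ independent samples from each marginal has expected distance at least $\varepsilon/2$ from monotonicity. The two cases above then apply unchanged.
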